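\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\br}{\mathbf{r}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\sect}[1]{\bigskip\begin{center}{\bf #1}\end{center}}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\smallskip\noindent{\em Proof.}\ }
\newcommand{\epf}{$\;\;\Box$\par\medskip}

\begin{document}

\begin{center}
{\Large\bf On the realization of links by primes\\ in arithmetic Dijkgraaf-Witten theory}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
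\end{center}

\footnotetext{2020 Mathematics Subject Classification: 11R32, 11R34, 11R37, 57K10, 81T45.\\
Key words: arithmetic topology, arithmetic Chern-Simons theory, Dijkgraaf-Witten theory, class field towers, Milnor invariants}

{\small\noindent
Abstract: Let $p$ be an odd regular prime. We show that every link in every closed oriented $3$-manifold is realized by primes of a number field, with one prime for each component, up to any given finite $p$-group quotient of the link group. The maximal pro-$p$ extension unramified outside these primes has exactly this quotient as its Galois group, inertia and Frobenius elements are the meridians and longitudes, and all arithmetic Chern-Simons invariants equal the topological ones. Hence every topological Dijkgraaf-Witten partition function of a link with a $p$-group as gauge group is an arithmetic one. For the empty link, this extends Ozaki's theorem on $p$-class field towers by prescribing the Artin-Verdier fundamental class as well as the group.}

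\medskip
{\small\bf
\begin{center}Contents.\end{center}
\noindent Introduction\\
1. Preliminaries on Chern-Simons invariants\\
2. Topological models\\
3. A Grunwald theorem with few auxiliary primes\\
4. Arithmetic realization\\
5. Partition functions, class field towers and Milnor invariants\\
References}

\sect{Introduction}

Minhyong Kim's arithmetic Chern-Simons theory ([Ki], [CKKPY]) transports the finite gauge theories of [DW] to number rings, following the analogies of arithmetic topology ([Mo2]). In [HKM] Hirano, J. Kim and Morishita gave it the shape of a topological quantum field theory: a finite set of primes has a quantum space, its complement has a partition function, and these glue as they do for links. Thus number rings obey the formal rules of $3$-dimensional topology. The converse question is basic to the whole analogy: {\em which $3$-manifolds and links actually occur among number rings and primes?}

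Some parts of an answer are known. Mod $p$ linking numbers of primes can be prescribed ([La], [Fe]), and there are Borromean triples of primes ([Mo1], [V]). Non-zero arithmetic Chern-Simons invariants were found for particular groups in [CKKPY], [BCGKPT] and [LP]. Ozaki proved that every finite $p$-group is the Galois group of a $p$-class field tower ([O]; see [HMR], [MS], [KiK] for refinements). His theorem concerns the group and not the fundamental class, which is what Chern-Simons invariants measure. Sawin and Wood study the group together with this class ([SW]). They prove distribution and existence theorems for function fields, and make conjectures for number fields.

In this paper we answer the question for $p$-groups, when $p$ is an odd regular prime: all links in all closed oriented $3$-manifolds occur, to any finite depth.

We begin with the topological side. Let $X$ be the exterior of a link with $r\geq 0$ components in a closed, connected, oriented $3$-manifold, and let $m_i,l_i\in\pi_1(X)$ be a meridian and a longitude of the $i$-th component. Let $G$ be a finite $p$-group, $N$ a power of $p$ and $c\in Z^3(G,\Z/N)$. A homomorphism $\rho:\pi_1(X)\to G$ and a trivialization $x$ of $c$ on the boundary have a Chern-Simons invariant $CS^x_X(\rho)\in\Z/N$.

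On the arithmetic side, let $k$ be a number field with enough $p$-power roots of unity and let $S=\{\fp_1,\dots,\fp_r\}$ be a set of primes not dividing $p$. We write $G_S(k)$ for the Galois group of the maximal pro-$p$ extension of $k$ unramified outside $S$. The objects correspond as follows; the definitions are given in Section 1.

\begin{center}
\begin{tabular}{|c|c|}
\hline
link group $\pi_1(X)$ & Galois group $G_S(k)$\\ \hline
meridian and longitude & inertia generator and Frobenius\\
$(m_i,l_i)$ & standard pair $(\tau_i,\sigma_i)$ at $\fp_i$\\ \hline
Chern-Simons invariant $CS^x_X$ & Chern-Simons invariant $CS^x_{k,S}$\\ \hline
partition function $Z_X$ & partition function $Z_{k,S}$\\ \hline
\end{tabular}
\end{center}

\hd{Main Theorem.}{\em Let $p$ be an odd prime and let $X$ be as above. Let $f:\pi_1(X)\to\Gamma$ be any homomorphism to a finite $p$-group, and let $N>1$ be a power of $p$ divisible by the exponent of $\Gamma$. Then there is a power $N_1$ of $p$ with the following property. Let $k_0$ be any number field which contains the $N_1$-th roots of unity and whose $p$-class field tower is finite. Then infinitely many finite extensions $k$ of $k_0$ have a set $S=\{\fp_1,\dots,\fp_r\}$ of $r$ primes not dividing $p$, standard pairs $(\tau_i,\sigma_i)$ at $\fp_i$, and an isomorphism
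$$\theta:G_S(k)\stackrel{\sim}{\longrightarrow}\Gamma \leqno{(0.1)}$$
such that
$$\theta(\tau_i)=f(m_i),\quad \theta(\sigma_i)=f(l_i)\qquad(1\leq i\leq r), \leqno{(0.2)}$$
$$CS^x_{k,S}(\theta)=CS^x_X(f)\quad\mbox{for all } c\in Z^3(\Gamma,\Z/N)\mbox{ and all }x. \leqno{(0.3)}$$}

The finiteness of the tower of $k_0$ is necessary for (0.1). If $p$ is regular, the field of $N_1$-th roots of unity has class number prime to $p$ ([Wa; Corollary 10.5]), so a field $k_0$ always exists. For odd regular $p$ we obtain the following consequences.
\smallskip

\noindent (i) For every $X$ and $N$ there is a single pair $(k,S)$ such that
$$Z_{k,S}=Z_X \leqno{(0.4)}$$
for all $p$-groups $G$ of order at most $N$ and all $c\in Z^3(G,\Z/N)$ (Theorem 5.1.1).\\
(ii) Every finite $p$-group $\Gamma$, together with the reduction mod $N$ of any class in $H_3(\Gamma,\Z)$, is a $p$-class tower group together with its Artin-Verdier fundamental class (Theorem 5.2.1).\\
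(iii) The Milnor invariants of any link in $S^3$, including those with repeated indices, are realized by primes, up to any length and modulo any power of $p$ (Theorem 5.3.1).
\smallskip

\noindent The field $k$ depends on the link and on the depth. We prove nothing for $p=2$.

Ozaki's construction proceeds by base changes of degree $p$, and a base change multiplies the fundamental class by its degree. We therefore create the whole group in one step. The proof has three parts. First, we replace $X$ by an irregular branched covering of a link exterior, whose monodromy group is a $p$-group extended by a group of order prime to $p$. Second, we copy this covering over a number field $F$. The difficulty is that Chebotarev's theorem says nothing about the Frobenius of a prime in an extension ramified at that same prime. We do not control these self-linking invariants. Instead we cancel them against Milnor invariants with distinct indices, which we assign at random on a large box of primes. The number of auxiliary primes needed is independent of $F$ (Theorem 3.1.2). Third, because of this independence, we can take $F$ so large that its units rule out all unwanted extensions.

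The use of units in the last part is the idea of [O] and [HMR]. Boxes of primes and their multilinear symbols come from Smith ([Sm]; see also [KP]), and the use of many copies of each generator goes back to Shafarevich (cf. [NSW; IX, \S 6]). We also use Koch's presentations ([Ko]), read as link groups as in [Mo1], and a lemma of Levine on trees ([Le]).

Section 1 fixes the definitions. Section 2 builds the topological model and Section 3 proves the Grunwald theorem. The Main Theorem is proved in Section 4, and its consequences are derived in Section 5.

\medskip\noindent
{\em Notation.} Throughout, $p$ is an odd prime and $(\zeta_{p^a})_a$ is a compatible system of primitive roots of unity. For a number field $K$, $G_K$ is the absolute Galois group and $r_2(K)$ is the number of complex primes. For a finite prime $v$, $D_v$ is the maximal pro-$p$ quotient of the absolute Galois group of $K_v$. A character has values in $\Fp$ unless stated otherwise. We put $[a,b]=aba^{-1}b^{-1}$, and we write $\gamma_n$ for the lower central series and $\gr_n=\gamma_n/\gamma_{n+1}$. Subgroups and homomorphisms of profinite groups are closed and continuous. The $3$-cocycles $c$ are normalized (cf. [HKM; Remark 4.1.2]).

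\sect{1. Preliminaries on Chern-Simons invariants}

In this section, we identify the local theory at a tame prime with that of a torus, and we write the two Chern-Simons invariants in the same form.

\hd{1.1. Standard pairs.}
Let $N_1$ be a power of $p$, let $K$ be a number field containing $\zeta_{N_1}$, and let $v\nmid p$. The group $D_v$ has a presentation by an inertia generator $\tau$, a Frobenius lift $\sigma$ and the relator $\tau^{{\rm N}v-1}[\tau,\sigma]$. We call $(\tau,\sigma)$ a {\em standard pair} if
$$\inv_v(\chi\cup\chi')=\chi(\tau)\chi'(\sigma)-\chi(\sigma)\chi'(\tau) \leqno{(1.1.1)}$$
for all $\chi,\chi':D_v\to\Z/N_1$. The cup product is perfect and alternating, so this can be arranged by replacing $\tau$ with a power. The condition concerns only the action of $\tau$ on an $N_1$-th root of a prime element. Hence $\tau$ remains standard over unramified extensions of $K_v$. When we regard a standard pair as a pair in a global Galois group, a prolongation of $v$ is part of the choice. A standard pair defines a surjection $\epsilon_v:D_v\to(\Z/N_1)^2$.

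\hd{Lemma 1.1.2.}{\em Let $N\mid N_0$ and $NN_0\mid N_1$. Let $T$ be the oriented torus with $\pi_1(T)=\Z^2$. Let $Q\supset N_0\Z^2$ be a subgroup of $\Z^2$, and let $T_Q\to T$ and $K_Q/K_v$ be the corresponding covering and extension. Then}
$$\inv_{K_Q}(\epsilon_v^*\xi)=\langle\xi,[T_Q]\rangle\qquad(\xi\in H^2(Q/N_0\Z^2,\Z/N)).$$
\pf Both sides are preserved by corestriction, so let $Q=\Z^2$. The periodic resolutions show that inflation from $\Z/N_0$ to $\Z/NN_0$ is zero on $H^i(-,\Z/N)$ for $i\geq2$. By the K\"unneth formula, $\xi$ inflates to a multiple of the cup product of the two coordinates of $(\Z/NN_0)^2$. Now apply (1.1.1).\epf

The same computation shows that inflation from $(\Z/N)^2$ to $(\Z/N^2)^2$ is zero on $H^3(-,\Z/N)$.

\hd{1.2. Chern-Simons invariants.}
By a {\em link exterior} we mean a compact, connected, oriented $3$-manifold $X$ whose boundary consists of tori $T_1,\dots,T_r$, each with a chosen primitive class $m_i$, its meridian. We choose base paths, and longitudes $l_i$ such that $(m_i,l_i)$ gives the boundary orientation. The {\em boundary values} of a homomorphism $\rho$ on $\pi_1(X)$ are the pairs $(\rho(m_i),\rho(l_i))$.

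Let $G$ be a finite group of exponent dividing $N$ and let $c\in Z^3(G,\Z/N)$. A commuting pair in $G$ is a homomorphism $(\Z/N^2)^2\to G$. A {\em trivialization} of the pair is a $2$-cochain on $(\Z/N^2)^2$ whose coboundary is the pull-back of $c$. It exists by 1.1. Let $\rho:\pi_1(X)\to G$ and let $x=(x_i)$ be trivializations of its boundary values. Then $CS^x_X(\rho)$ is the value of the relative cocycle $(c\circ\rho,x)$ on the fundamental class of $X$. If $c\circ\rho=d\beta$, Stokes' formula gives
$$CS^x_X(\rho)=\sum_{i=1}^r\langle\beta|_{T_i}-x_i,[T_i]\rangle. \leqno{(1.2.1)}$$
If $(X,\rho)$ and $(X',\rho')$ have the same boundary values, then $X\cup(-X')$ defines a class $\delta\in H_3(G,\Z)$, and
$$CS^x_X(\rho)-CS^x_{X'}(\rho')=\langle c,\delta\rangle\quad\mbox{for all $c$ and $x$}. \leqno{(1.2.2)}$$

Let $k$ contain $\zeta_{N^3}$, and let $S=\{\fp_1,\dots,\fp_r\}$ be primes not dividing $p$, with standard pairs $(\tau_i,\sigma_i)$. Let $\rho:G_S(k)\to G$, and let $x=(x_i)$ be trivializations of its boundary values $(\rho(\tau_i),\rho(\sigma_i))$. Since $H^3(G_k,\Z/N)=0$, we can write $c\circ\rho=d\beta$ on $G_k$. We put
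$$CS^x_{k,S}(\rho)=\sum_v\inv_v(\beta|_v-x_v), \leqno{(1.2.3)}$$
where $v$ runs over the finite primes. Here $x_{\fp_i}=\epsilon_{\fp_i}^*x_i$, and for $v\notin S$, $x_v$ is a cochain on the unramified quotient $\widehat{\Z}$ with $dx_v=c\circ\rho$. Almost all terms vanish, and the sum is independent of $\beta$ by the reciprocity law. For $S=\emptyset$ this is Kim's invariant, by the decomposition formula ([CKKPY], [HKM; Theorem 5.2.1]).

Fix a trivialization of each commuting pair of $G$. The partition functions are the following functions of an $r$-tuple $\varrho$ of commuting pairs:
$$Z_X(\varrho)=\frac{1}{\#G}\sum_\rho\zeta_N^{CS^x_X(\rho)},\qquad Z_{k,S}(\varrho)=\frac{1}{\#G}\sum_\rho\zeta_N^{CS^x_{k,S}(\rho)}. \leqno{(1.2.4)}$$
The sums run over the homomorphisms from $\pi_1(X)$, resp.\ $G_S(k)$, to $G$ with boundary values $\varrho$. In the notation of [HKM; (5.2.3)], $Z_{k,S}$ is the element $\langle Z_{\overline{X}_{S\cup S_p}},Z_{V_{S_p}^*}\rangle$ of the quantum space ${\cal H}_S$, where $S_p$ is the set of primes over $p$.

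\sect{2. Topological models}

In this section, we replace $(X,f)$ by a branched covering whose monodromy is accessible to class field theory.

\hd{2.1. Cancelling abelian characters.}
Let $\Gamma$ be a finite $p$-group and let $g_1,\dots,g_r\in\Gamma$. Put $A=\Gamma^{\rm ab}$ and let $A_0\subset A$ be generated by the images of the $g_i$.

\hd{Lemma 2.1.1.}{\em Let ${\cal L}$ be a link in a closed, connected, oriented $3$-manifold $M$ and let $\alpha:\pi_1(M)\to A/A_0$ be a homomorphism. There are a degree one map $M'\to M$, which is a homeomorphism over a neighborhood of ${\cal L}$, links ${\cal L}_1,\dots,{\cal L}_s$ in $M'$, disjoint from each other and from ${\cal L}$, and homomorphisms $f_j:\pi_1(M'\setminus{\cal L}_j)\to\Gamma$ such that:\\
{\rm (1)} for suitable longitudes, each boundary value of $f_j$ is conjugate to some $(g_i,1)$;\\
{\rm (2)} the sum of the images of the $f_j$ in $A/A_0$ is the pull-back of $\alpha$;\\
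{\rm (3)} if $r=0$, then ${\cal L}_j=\emptyset$ and $f_{j*}[M']=0$ in $H_3(\Gamma,\Z)$.}
\pf Write $\alpha$ as a sum of terms $\chi\cdot a$, where $a\in A/A_0$ has order $e$ and $\chi\in H^1(M,\Z/e)$. We treat one term at a time. Each modification below takes place in a ball or a solid torus away from the links already present, so the earlier $f_j$ can be pulled back.

Let $b\chi\in H^2(M,\Z)$ be the Bockstein of $\chi$ and put $\lambda(\chi)=\langle\chi\cup b\chi,[M]\rangle\in\Z/e$. The lens space $L(e,1)$ has a class with $\lambda=\pm1$. After a connected sum with copies of it, we find a class $\eta$, supported on these copies, with $\lambda(\eta)=-\lambda(\chi)$. Then $\chi$ is the sum of the two classes $(\chi\pm\eta)/2$, on which $\lambda$ vanishes. So we may assume $\lambda(\chi)=0$.

Let ${\cal K}$ be a knot dual to $b\chi$ and let $M_{\cal K}$ be its exterior. We can lift $\chi$ to an integral cochain $\tilde\chi$ whose coboundary is $e$ times a Thom cocycle of ${\cal K}$. On $M_{\cal K}$ it is a cocycle with value $e$ on the meridian. Since $\chi({\cal K})=\pm\lambda(\chi)=0$, it vanishes on some longitude. Lift $a$ to $g\in\Gamma$ and write
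$$g^e=[u_1,v_1]\cdots[u_h,v_h]\,g_{i_1}\cdots g_{i_n}.$$
Let $C$ be a surface of genus $h$ with one boundary circle and $n$ marked points. Put $M'=M_{\cal K}\cup(C\times S^1)$, where $\partial C$ is glued to the meridian and $S^1$ to the above longitude. Collapsing $C$ to a disc gives $M'\to M$. Let ${\cal L}_1$ be the product of the marked points with $S^1$.

Let $Y$ be the $2$-complex obtained by attaching $C$ to a circle by a map of degree $e$. The class $\tilde\chi$ and the projection to $C$ define a map $M'\to Y$. The displayed relation defines a homomorphism to $\Gamma$ on the fundamental group of $Y$ minus the marked points. Let $f_1$ be its pull-back. It satisfies (1), and it satisfies (3) because $\dim Y=2$. We have $H_1(Y)=\Z/e\oplus\Z^{2h}$. The first coordinate pulls back to $\chi$, as one sees by collapsing $C$. So the image of $f_1$ in $A/A_0$ is $\chi a+\sum_j(u_j^*u_j+v_j^*v_j)$ with $u_j^*,v_j^*\in H^1(M',\Z)$. We cancel the last terms by the homomorphisms $u_j^{-u_j^*}$ and $v_j^{-v_j^*}$, which factor through $\Z$.\epf

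\hd{2.2. An irregular branched covering.}
A commuting pair $(\mu,\lambda)$ in a group $G$ has a class $\mu\wedge\lambda\in H_2(G,\Z)$. It is invariant under conjugation, antisymmetric, and additive as $\lambda$ varies in the centralizer of $\mu$. Since $H_2$ is the oriented bordism group in dimension two, we have:
\smallskip

\noindent(2.2.1) A finite family of commuting pairs is, up to conjugation of each pair, the family of boundary values of a homomorphism from the group of a link exterior to $G$ if and only if $\sum\mu\wedge\lambda=0$.
\smallskip

\noindent A finite connected covering of a link exterior is again a link exterior. The meridian of a covering torus is the least positive multiple of the meridian which lifts to it.

\hd{Proposition 2.2.2.}{\em Let $f:\pi_1(X)\to\Gamma$ be as in the Main Theorem. There are a finite $p$-group $P$ with an action of a cyclic group $\Phi$ of order prime to $p$, a $\Phi$-stable subgroup $P_1$, a surjection $\pr:P_1\rtimes\Phi\to\Gamma$, a link exterior $B$ and a surjection $\varphi:\pi_1(B)\to P$ with the following properties. Let $\tilde B\to B$ be the covering belonging to $P_1$. Call $g\in P$ admissible if $\pr(\langle g'\rangle\cap P_1)=1$ for every conjugate $g'$ of $g$ in $P\rtimes\Phi$.\\
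{\rm (1)} The admissible elements generate $P$.\\
{\rm (2)} There are $r$ distinguished boundary tori of $\tilde B$, whose meridians cover those of $B$ once, such that $\pr\circ\varphi$ kills the meridians of all other boundary tori. Let $\tilde X$ be obtained by filling in the other tori. For suitable base paths and longitudes, $(\tilde X,\pr\circ\varphi)$ has the same boundary values and the same Chern-Simons invariants as $(X,f)$.\\
{\rm (3)} The kernel of $\pr$ is normally generated by $\Phi$ and the images of the non-distinguished meridians.}
\pf Put $g_i=f(m_i)$ and $g_i'=f(l_i)$, and let $A_0\subset A$ be as in 2.1. Let $e$ be the exponent of $\Gamma$. Let $q>3$ be a power of $p$, large enough for the finitely many uses of Lemma 2.1.1 below and larger than $r$. Put $V=\mathbb{F}_q$ and $\Phi=\mathbb{F}_q^\times$. For $g\in\Gamma$ and $u\in V$, let $g^{(u)}\in\Gamma^V$ be $g$ in the coordinate $u$. Let $\nu:\Gamma^V\rtimes V\to A$ be the sum of the $\Gamma$-coordinates. We define
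$$P_0=\nu^{-1}(A_0),\qquad P=\{(y_b)\in P_0^{\Z/e}\mid\nu(y_b)\mbox{ is independent of }b\}\rtimes\langle z\rangle,$$
where $z$ is the cyclic shift of the $e$ blocks. The group $\Phi$ acts through multiplication on $V$. Then $P\rtimes\Phi$ lies in the wreath product of $\Gamma$ with the symmetric group of $\Z/e\times V$. Let $P_1\subset P$ be the stabilizer of $(0,0)$ and let $\pr$ be the $\Gamma$-coordinate at $(0,0)$.

We use the following remark twice. If $V'\subset V$ has at least three elements, the elements $g^{(u)}(g^{(u')})^{-1}$ with $u,u'\in V'$ generate ${\rm Ker}(\nu)\cap\Gamma^{V'}$. Indeed, their commutators include all $[g,g']^{(u)}$.

(1) An element which is conjugate in the wreath product to a pure permutation is admissible. The $\Gamma^V$-conjugates of $V$ generate ${\rm Ker}(\nu)$ by the remark, so admissible elements generate ${\rm Ker}(\nu)^{\Z/e}$. Let $\mu_i\in P$ be $g_i^{(0)}$ in every block. Since $g_i^e=1$, the element $\mu_iz$ is conjugate to $z$ in the wreath product. The elements $z$ and $\mu_iz$ generate $P/{\rm Ker}(\nu)^{\Z/e}=A_0\times\langle z\rangle$.

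(2) {\em Step 1.} Apply Lemma 2.1.1 to the given link, with $\alpha$ equal to minus the image of $f$ in $A/A_0$. Put $f$ in the coordinate $0$ and the $f_j$ in distinct non-zero coordinates. This gives a homomorphism to $P_0\cap\Gamma^V$. Up to conjugation in $P_0$, its boundary values are one pair $(g_i^{(0)},y)$ with $y_0=g_i'$ for each $i$, and further pairs $(g_i^{(u)},y)$ with $y_u=1$. Translating $u$ to $0$ and using additivity, we find $\lambda_i\in P_0\cap\Gamma^V$ with $0$-th coordinate $g_i'$ such that
$$\sum_ig_i^{(0)}\wedge\lambda_i=0\quad\mbox{in }H_2(P_0,\Z).$$

{\em Step 2.} By (2.2.1) these pairs are the boundary values of a homomorphism $\varphi_0$ to $P_0$ on the exterior of a link ${\cal K}_1\cup\dots\cup{\cal K}_r$. Add split unknots whose meridians are sent to the $\Gamma^V$-conjugates of the elements of $V$. Now the images of the meridians generate $P_0$. By [Li], the ambient manifold contains a framed link on which surgery gives $S^3$. Pushing its components across our link, we make $\varphi_0$ trivial on each of them. We perform the surgery, and so we may assume that our link lies in $S^3$. Then $\nu\circ\varphi_0=\sum_i{\rm lk}(-,{\cal K}_i)g_i$.

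Choose distinct $u_1,\dots,u_r\in V$, and for $b\neq0$ put $\varphi_b=\prod_i(g_i^{(u_i)})^{{\rm lk}(-,{\cal K}_i)}$. Then $(\varphi_b)_b$ is a homomorphism to $P$. Its boundary value at ${\cal K}_i$ is conjugate to a pair $(\mu_i,\lambda_i')$ with $\lambda_i'\in(\Gamma^V)^{\Z/e}$. The coordinate of $\lambda_i'$ at $(b,0)$ is $g_i'$ for $b=0$ and a power of $g_i$ for $b\neq0$. The other meridians have admissible images. We replace $(\mu_i,\lambda_i')$ by the two pairs $(\mu_i,\lambda_i'z)$ and $(z,\mu_i)$, and we add the pair $(g,1)$ for every admissible $g$. The sum in $H_2(P,\Z)$ is still zero, so (2.2.1) gives $B$ and $\varphi$. The image of $\varphi$ meets the conjugacy class of every admissible element. Hence it is $P$, by (1) and the Frattini argument.

The tori of $\tilde B$ over the torus with boundary value $(\mu_i,\lambda_i'z)$ correspond to the orbits $\Z/e\times\{u\}$. We distinguish the one with $u=0$. Its boundary value is the image under $\pr$ of $(\mu_i,(\lambda_i'z)^e)$, which is $(g_i,g_i')$ after a change of longitude. For $u\neq0$ the meridian is $g_i^{(-u)}$ in every block, and $\pr$ kills it. All remaining meridians are killed because they lie over admissible ones.

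{\em Step 3.} It remains to correct the class $\delta\in H_3(\Gamma,\Z)$ of (1.2.2). Any element of this finite group is represented by a closed oriented $3$-manifold with a homomorphism $f'$ to $\Gamma$. Apply Lemma 2.1.1 to it with $r=0$ and $\alpha=-f'^{\,\rm ab}$. We get a closed manifold with a homomorphism to ${\rm Ker}(\nu)\cap\Gamma^V$ such that the classes of its coordinates add up to the given element. Place this homomorphism in the block $0$. The covering belonging to $P_1$ is trivial over this manifold. So its connected sum with $B$ changes the class of $\tilde X$ by the given element, and we can make $\delta=0$.

(3) Let $R\subset{\rm Ker}(\pr)$ be the normal subgroup in question. It contains all admissible elements of $P_1$, hence the copy of ${\rm Ker}(\nu)$ in each block $b\neq0$. The quotient of $P_1$ by these copies is $P_0\cap\Gamma^V$. In it, the commutators of $\Phi$ with $g^{(0)}(g^{(u)})^{-1}$ give all $g^{(u)}(g^{(u')})^{-1}$ with $u,u'\neq0$, hence ${\rm Ker}(\nu)\cap\Gamma^{V\setminus0}$. Together with the meridians $g_i^{(u)}$, $u\neq0$, these generate $P_0\cap\Gamma^{V\setminus0}$, as required.\epf

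\hd{2.3. The pro-$p$ group $\Pi$.}
Removing further knots from $B$ does not affect Proposition 2.2.2. By [Li] we may therefore assume that $B$ is homeomorphic to the exterior of a link in $S^3$. We keep our meridians, which need not be the meridians in $S^3$. Write this link as the closure of a string link with $d$ strands ([HL]), and remove also its axis, that is, the boundary of the disc along which the string link is closed up. Let $t$ be the meridian of the axis, so that $\varphi(t)=1$.

The two inclusions of the punctured disc in the exterior of the string link are homology equivalences. By Stallings' theorem ([St]) they induce isomorphisms of pro-$p$ fundamental groups. Hence the pro-$p$ completion of $\pi_1(B)$ is $\fF_d\rtimes\Z_pt$. Here $\fF_d$ is free on loops $x_1,\dots,x_d$ around the punctures, and $t$ sends each $x_i$ to a conjugate. The group of the torus around the $i$-th strand is generated by $x_i$ and an element of $\fF_d\,t$.

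Let $\fF$ be the free pro-$p$ product of copies $\phi\fF_d$ $(\phi\in\Phi)$, with $t$ acting on each copy as on $\fF_d$. We put
$$\Pi=\fF\rtimes\Z_pt.$$
The group $\Phi$ permutes the copies and fixes $t$, and $\varphi$ extends to an equivariant surjection $\varphi:\Pi\to P$. The elements with admissible image generate $\fF_d$, since they include the kernel of $\fF_d\to P$. So $\fF_d$ has a basis $a_1,\dots,a_d$ with admissible images. We put $a_0=t$.

\hd{Lemma 2.3.1.}{\em {\rm (1)} The cohomological dimension of $\Pi$ is at most $2$.\\
{\rm (2)} The elements $t$ and $\phi a_i$ $(i\geq1)$ form a basis of $\Pi^{\rm ab}$. The Lie algebra $\gr\Pi$ is the product of $\Z_pt$ and the free Lie algebra on the $\phi a_i$ $(i\geq 1)$.\\
{\rm (3)} A class in $H^2(\Pi,\Fp)$ is zero if it vanishes on $\phi\,\pi_1(T)$ for all $\phi\in\Phi$ and all boundary tori $T$ of $B$.}
\pf (1) is clear. The element $t$ acts trivially on $\fF^{\rm ab}$, hence on $\gr\fF$. So $\gamma_n\Pi=\gamma_n\fF$ for $n\geq2$, which gives (2). By the Hochschild-Serre spectral sequence, every class in $H^2(\Pi,\Fp)$ is $\chi\cup t^*$, where $t^*$ is the projection to $\Z_pt$ modulo $p$ and $\chi(t)=0$. Its value on the $\phi$-conjugate of the $i$-th torus is $\pm\chi(\phi x_i)$. This gives (3).\epf

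\sect{3. A Grunwald theorem with few auxiliary primes}

In this section, we construct Galois extensions with prescribed local behavior, using a number of auxiliary primes which does not depend on the base field.

\hd{3.1. Statement.}
Let $\Phi$ be a finite group of order prime to $p$ acting on a pro-$p$ group $\Pi$. Let $a_0,\dots,a_d$ be elements whose $\Phi$-conjugates generate $\Pi$. We assume:
\smallskip

\noindent(3.1.1) The kernel of the map $(\phi,i)\mapsto\phi a_i$ from the free Lie $\Z_p$-algebra on $\Phi\times\{0,\dots,d\}$ onto $\gr\Pi$ is generated, as an ideal, in degrees at most $2$.
\smallskip

\noindent The group of 2.3 satisfies this by Lemma 2.3.1 (2). Let $O$ be a $\Phi$-stable open normal subgroup of $\Pi$ and choose $n_0\geq2$ with $\gamma_{n_0}\Pi\subset O$. We put
$$J=\{0,\dots,d\}\times\{0,\dots,n_0\},\qquad J_0=\{0,\dots,d\}\times\{0\},$$
and $a_j=a_i$ for $j=(i,i')\in J$. For a Galois extension $E/F$ with group $\Phi$, a {\em split prime} is a prime of $E$, not dividing $p$, whose stabilizer in $\Phi$ is trivial.

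\hd{Theorem 3.1.2.}{\em For every sufficiently large power $N_1$ of $p$ the following holds. Suppose we are given\\
{\rm (a)} a Galois extension $E/F$ of number fields with group $\Phi$ such that $\zeta_{N_1}\in F$;\\
{\rm (b)} finitely many commuting pairs $(\mu_i,\lambda_i)$ in $\Pi$ with $\sum_i\mu_i\wedge\lambda_i=0$ in $\bigwedge^2\Pi^{\rm ab}$, and pairwise non-conjugate split primes $w_i$;\\
{\rm (c)} a finite $\Phi$-stable set $\Sigma$ of primes of $E$ which contains the $w_i$ and the primes over $p$, and which generates the class group;\\
{\rm (d)} elements $h_j$ of $H=G_\Sigma(E)^{\rm ab}\otimes\Z/N_1$ for $j\in J\setminus J_0$.\\
Then there are pairwise non-conjugate split primes $y_j\notin\Sigma$ $(j\in J)$ and a surjection $\rho:G_F\to(\Pi/O)\rtimes\Phi$ lifting $G_F\to\Phi$ such that:\\
{\rm (1)} $\rho$ sends a standard pair at $w_i$ to $(\mu_i,\lambda_i)$ and a standard pair at $y_j$ to $(a_j,1)$;\\
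{\rm (2)} $\rho|_{G_E}$ is unramified outside the conjugates of the $w_i$ and the $y_j$;\\
{\rm (3)} the Frobenius of $y_j$ in $H$ is $h_j$ for $j\notin J_0$.}
\medskip

The proof occupies the rest of this section. We put $\Lambda=\Z/N_1$. Since $p\nmid\#\Phi$, taking $\Phi$-invariants is exact on $\Z_p[\Phi]$-modules. We refer to this as averaging.

\hd{3.2. Trees and random functions.}
Fix a total order on $J$ and put $\tilde J=\Phi\times J$. For $w=(\phi,j)\in\tilde J$ we call $j$ the {\em index} of $w$ and put $a_w=\phi a_j$. Let $\fL=\bigoplus_n\fL_n$ be the free Lie $\Z_p$-algebra on letters $X_w$ $(w\in\tilde J)$, inside the free associative algebra. A monomial is {\em multilinear} if the indices of its letters are distinct. Let $\fL_n^{\rm ml}$ be the multilinear part of $\fL_n$. The substitution $X_w\mapsto a_w$ defines a map $\fL\to\gr\Pi$, written $\delta\mapsto\bar\delta$. It maps $\fL_n^{\rm ml}$ onto $\gr_n\Pi$ for $n\leq n_0$. We recall the usual basis of the multilinear part:
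\smallskip

\noindent(3.2.1) The brackets $[\cdots[X_{w_1},X_{w_2}],\dots,X_{w_n}]$, in which the indices are distinct and $w_1$ has the largest one, form a basis of $\fL_n^{\rm ml}$. The corresponding coordinate of an element is its coefficient at the monomial $X_{w_1}\cdots X_{w_n}$.
\smallskip

For $n\geq2$, let ${\cal D}_n$ be the module of families $(\delta_w)_{w\in\tilde J}$ in $\fL_{n-1}$ such that each $X_w\delta_w$ is multilinear and $\sum_w[X_w,\delta_w]=0$. For $n\geq3$ let $b_n:\gr_1\Pi\otimes\gr_{n-1}\Pi\to\gr_n\Pi$ be the bracket. For $n=2$ put $b_2(a\otimes a')=a\otimes a'-a'\otimes a$.

\hd{Lemma 3.2.2.}{\em Let $2\leq n\leq n_0$ and let $(\lambda_w)_{w\in\tilde J}$ be a family in $\gr_{n-1}\Pi$ with $b_n(\sum_wa_w\otimes\lambda_w)=0$. Then there is $(\delta_w)\in{\cal D}_n$ with $\bar\delta_w=\lambda_w$ for all $w$.}
\pf We first prove the case we need of Levine's result [Le]. Let $\fL'$ be a free Lie $\Z_p$-algebra on letters $x$. Write $u\in\fL'$ as $\sum_xx\cdot\partial_xu$ in the enveloping algebra, and put
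$$T(u,v)=\sum_xx\otimes{\rm ad}(\partial_xu)v\in\fL'_1\otimes\fL'.$$
The bracket sends $T(u,v)$ to $[u,v]$, and
$$T([u,u'],v)=T(u,[u',v])-T(u',[u,v]).$$
We call $T(u,v)+T(v,u)$ a {\em tree}. Modulo the span of the trees, $T$ is alternating, because $p$ is odd, and the last identity says that it is a $2$-cocycle of $\fL'$ with trivial coefficients. As $\fL'$ is free, $T(u,v)$ is then a linear function of $[u,v]$. Since $T(x,v)=x\otimes v$, the trees span the kernel of the bracket $\fL'_1\otimes\fL'\to\fL'$.

Now let $\fL'$ be the free Lie algebra in (3.1.1) and let $I$ be the kernel there. We call the image of $w\in\tilde J$ in $\Phi\times\{0,\dots,d\}$ its color. Let $\bar{\cal D}\subset\bigoplus_w\gr_{n-1}\Pi$ be the image of ${\cal D}_n$. Multilinear trees of $\fL$ lie in ${\cal D}_n$, and each color occurs with $n_0+1$ indices. Let $w,w'$ have the same color. Any bracket of length $n-1$ in the colors lifts to a multilinear bracket $v$ avoiding the indices of $w$ and $w'$. The trees attached to $(X_w,v)$ and $(X_{w'},v)$ differ in $\bar{\cal D}$ by the family with $\bar v$ at $w$, $-\bar v$ at $w'$ and $0$ elsewhere. Hence $\bar{\cal D}$ contains the kernel of the map
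$$\bigoplus_w\gr_{n-1}\Pi\longrightarrow\fL'_1\otimes\gr_{n-1}\Pi$$
which adds the entries of each color. Moreover, every tree formed from brackets of letters of $\fL'$, of total degree $n$, lifts to a multilinear tree.

Lift the image of $(\lambda_w)$ to $\theta\in\fL'_1\otimes\fL'_{n-1}$. The bracket of $\theta$ lies in $[\fL'_1,I_{n-1}]$. For $n\geq3$ this holds because $I_n=[\fL'_1,I_{n-1}]$ by (3.1.1). For $n=2$ it holds because $[\fL'_1,I_1]$ is the kernel of $\bigwedge^2\fL'_1\to\bigwedge^2\gr_1\Pi$. So we may change the lift to make its bracket zero. Then $\theta$ is a combination of trees, and $(\lambda_w)\in\bar{\cal D}$.\epf

We write $[m]=\{1,\dots,m\}$.

\hd{Lemma 3.2.3.}{\em Let $1\leq n\leq\#J$ and $\epsilon>0$. For each $I\subset J$ with $\#I=n$ let $\Omega_I$ be a non-empty finite set, and put $\Omega=\prod_I\Omega_I$. For all large $m$ there are functions $\omega_I:[m]^I\to\Omega_I$ with the following property. If $Z\subset[m]^J$ is defined by conditions each of which involves fewer than $n$ coordinates, then $(\omega_I)_I$ takes each value in $\Omega$ at least $\#Z/\#\Omega-\epsilon m^{\#J}$ times on $Z$.}
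\pf Choose all values of the $\omega_I$ independently and uniformly. For a given $Z$ and a given element of $\Omega$, the count has mean $\#Z/\#\Omega$. It depends on $O(m^n)$ random variables, and each of them changes it by at most $m^{\#J-n}$. By the bounded differences inequality ([Mc]), the probability of failure is at most $\exp(-\epsilon'm^n)$, with $\epsilon'>0$ independent of $m$. There are only $\exp(O(m^{n-1}))$ sets $Z$.\epf

\hd{3.3. Presentations.}
We first fix the precision. We choose $\Phi$-stable open normal subgroups
$$O=O_{n_0}\supset O_{n_0-1}\supset\dots\supset O_1=O_0$$
of $\Pi$ by descending induction. Let $e_n$ be the exponent of $\Pi/O_n$. By compactness, for $n\geq2$ we can take $O_{n-1}$ so small that the following holds.
\smallskip

\noindent(3.3.1) If $b_n(\theta)$ vanishes in $\Pi/\gamma_{n+1}O_{n-1}$ (for $n=2$, in $(\Pi/\gamma_2O_1)^{\otimes2}$), then $\theta\in{\rm Ker}(b_n)+e_n(\gr_1\Pi\otimes\gr_{n-1}\Pi)$.
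\smallskip

\noindent We require that $N_1>1$ be divisible by $e_0$.

Let $E(p)$ be the maximal pro-$p$ extension of $E$. By the Schur-Zassenhaus theorem we may fix a section of $\Gal(E(p)/F)\to\Phi$, through which $\Phi$ acts on all the Galois groups below. By (c) and Kummer theory, $H$ is dual to the $\Sigma$-units modulo $N_1$-th powers, so it is a free $\Lambda$-module.

There is a free pro-$p$ group $\fF_\emptyset$ with $\Phi$-action and an equivariant map to $\Gal(E(p)/E)$ which induces $\fF_\emptyset^{\rm ab}\otimes\Lambda\simeq H$. To get it, take a free pro-$p$ group on a finite free $\Phi$-set which maps onto $G_\Sigma(E)$, and pass to a minimal $\Phi$-stable subgroup which still maps onto it. By Maschke's theorem the map is then an isomorphism on Frattini quotients. Equivariant homomorphisms from $\fF_\emptyset$ lift along equivariant surjections of pro-$p$ groups, because $\fF_\emptyset\rtimes\Phi$ has cohomological $p$-dimension at most one and complements to normal pro-$p$ subgroups are conjugate.

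Let $Y$ be a finite set of pairwise non-conjugate split primes outside $\Sigma$, with standard pairs. Transport these by $\Phi$ to standard pairs $(\tau_w,\sigma_w)$ at all $w\in\Phi Y$. Let $\fF_Y$ be the free product of $\fF_\emptyset$ and the free pro-$p$ group on $x_w$ $(w\in\Phi Y)$. Sending $x_w$ to $\tau_w$ gives an equivariant presentation
$$1\longrightarrow R\longrightarrow\fF_Y\longrightarrow G_{\Sigma\cup\Phi Y}(E)\longrightarrow1.$$
It is minimal, by Kummer theory and the unit theorem.

For $w\in\Sigma\cup\Phi Y$, the Demushkin group $D_w$ has a minimal presentation by a free group $\fF_w$ and one relator $r_w\in\fF_w^{N_1}\gamma_2\fF_w$. We use Magnus expansions, in which a generator $x$ is sent to $1+X$. Modulo $N_1$, the expansion of $r_w$ is $1+\omega_w+\cdots$, with $\omega_w$ alternating of degree $2$. By [NSW; (3.9.13)], after replacing $r_w$ with a unit power, we have $(\chi\otimes\chi')(\omega_w)=\inv_w(\chi\cup\chi')$ for all $\chi,\chi':D_w\to\Lambda$. At the conjugates of the $w_i$ and at $\Phi Y$ we use standard pairs and the relator of 1.1, which has this property.

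Choose lifts $\iota_w:\fF_w\to\fF_Y$ of the local maps, equivariantly for split $w$. We put $\br_w=\iota_w(r_w)$. For $w\in\Phi Y$ we take $\iota_w(\tau_w)=x_w$, and we call $\ell_w=\iota_w(\sigma_w)$ the {\em longitude}. Thus $\br_w=x_w^{{\rm N}w-1}[x_w,\ell_w]$.

By (c), $H^2(G_{\Sigma\cup\Phi Y}(E),\Fp)$ injects into the Brauer group, hence into the sum of the local groups. So the $\br_w$ generate $R$ as a normal subgroup (cf. [Ko; Chapters 6, 11]). The local invariants of a global class add up to zero. Applying this to the transgression of any $\fF_Y$-invariant homomorphism $R\to\Lambda$, we find $\prod_w\br_w\in R^{N_1}[R,\fF_Y]$. Therefore, in the Magnus algebra over $\Lambda$ truncated above degree $n_0+1$, there is an identity
$$\sum_w(\br_w-1)=\sum_w\sum_{(u,u')\neq(1,1)}\alpha_{w,u,u'}\,u\,(\br_w-1)\,u'. \leqno{(3.3.2)}$$
Here $u,u'$ are monomials and $\alpha_{w,u,u'}\in\Lambda$. We fix these coefficients. The letters are the $X_w$ and the {\em base letters} $b$, which belong to a basis of $\fF_\emptyset$ and form a basis of $H$. If $Y'\subset Y$, killing the $x_w$ with $w\notin\Phi Y'$ turns all these data into data of the same kind for $Y'$, and maps $R$ onto the group of relations for $Y'$.

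For $w\in\Sigma$ let $\pi_w:\fF_w\to H$ be the natural map. For a $\Lambda$-module $A$ we define
$$\partial:\bigoplus_{w\in\Sigma}\Hom(D_w,A)\longrightarrow H\otimes A;\qquad(\varepsilon_w)\mapsto\sum_w(\pi_w\otimes\varepsilon_w)(\omega_w).$$
By Poitou-Tate duality ([NSW; (8.6.10)]) and (c), the sequence
$$0\longrightarrow\Hom(H,A)\longrightarrow\bigoplus_{w\in\Sigma}\Hom(D_w,A)\stackrel{\partial}{\longrightarrow}H\otimes A\longrightarrow0 \leqno{(3.3.3)}$$
is exact for $A=\Lambda$. Its terms are then free, so it is exact for all $A$. It is $\Phi$-equivariant since $\zeta_{N_1}\in F$.

\hd{3.4. A box of primes.}
Let $I\subset J$ have $n$ elements, $1\leq n\leq n_0$, and largest element $j$. Let $\Omega_I$ be the set of the following pairs $(\xi,\eta)$. The element $\xi$ is a $\Lambda$-combination of multilinear brackets with set of indices $I\setminus\{j\}$. The element $\eta$ is a $\Lambda$-combination of brackets
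$$[X_{w_2},[\cdots,[X_{w_n},b]\cdots]],$$
where $w_2,\dots,w_n$ have set of indices $I\setminus\{j\}$ and $b$ is a base letter. The coefficients of $\eta$ at the monomials $X_{w_2}\cdots X_{w_n}b$ are arbitrary. For $n=1$ we have $\xi=0$ and $\eta\in H$. For a small $\epsilon$ and a large $m$, we choose functions $(\xi_I,\eta_I):[m]^I\to\Omega_I$ as in Lemma 3.2.3, for all $n\leq n_0$.

We now choose sets $Y_j$ of $m$ split primes, indexed by $[m]$, in increasing order of $j$. For an element of $[m]$, the index of the next prime $y\in Y_j$, we form a word in $\fF_{Y_{<j}}$, where $Y_{<j}=\bigcup_{j'<j}Y_{j'}$. Run over the sets $I$ with largest element $j$, in a fixed order, and over the points of $[m]^I$ whose last coordinate is the given one. Each such point selects earlier primes. Multiply together iterated commutators, in the generators of these primes and in the base generators, whose leading terms add up to the values of $\xi_I$ and $\eta_I$ at the point, using one fixed expression for each value.

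By Chebotarev's theorem there is a new split prime $y$ whose Frobenius equals the image of this word in any given finite quotient of $G_{\Sigma\cup\Phi Y_{<j}}(E)$. Put $Y=\bigcup_jY_j$. Since the relations for $Y$ map onto those for $Y_{<j}$, we can choose $\ell_y$ so that its image in $\fF_{Y_{<j}}$ has the same truncated Magnus expansion over $\Lambda$ as the word.

A {\em transversal} is an element $\by=(y_j)$ of $\prod_jY_j=[m]^J$. Killing all other primes, we get maps $\iota_w$, longitudes $\ell_w$, relators $\br_w$ and an identity (3.3.2) in one fixed group $\fF_J$, the free product of $\fF_\emptyset$ and the free group on $x_w$ $(w\in\tilde J)$. Let $h_w\in H$ be the image of $\ell_w$. By construction we have the following, for $w=(1,j)$ and $j=\max I$.
\smallskip

\noindent(3.4.1) The multilinear part of $\ell_w$ with set of indices $I\setminus\{j\}$ is $\xi_I(\by)$ plus a function of the data $\xi_{I'}(\by)$ with $I'\subsetneq I$. The corresponding part with one base letter is $\eta_I(\by)$ plus a function of $\xi_I(\by)$ and the data for $I'\subsetneq I$.
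\smallskip

The {\em support} of a Magnus coefficient of $\iota_w(g)$, where $w\in\Sigma$ and $g$ is a generator of $\fF_w$, is the set of indices in its monomial. For a coefficient of $\ell_w$ we add the index of $w$. The support of $\alpha_{w,u,u'}$ consists of the indices in $u$ and $u'$, and that of $w$ if $w\in\tilde J$. Each of these numbers depends only on the $y_j$ with $j$ in its support.

We fix a multiple $N_2$ of $N_1$, a power of $p$ independent of $m$, with the following property for all $n\leq n_0+1$. It exists by compactness, since $\gamma_n\fF_J$ consists of the elements whose expansion over $\Z_p$ is trivial below degree $n$.
\smallskip

\noindent(3.4.2) Suppose that the expansions of $g,g'\in\fF_J$ agree modulo $N_2$ below degree $n$. Then the degree $n$ part $\delta$ of $g'-g$ modulo $N_1$ is a Lie element, and $s(g')\equiv s(\delta)s(g)$ modulo $\gamma_{n+1}O_0$ for every homomorphism $s:\fF_J\to\Pi$.
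\smallskip

The {\em $n$-type} of a transversal is the list of all its data with support of size at most $n$: the values of $\xi_I$ and $\eta_I$, the Magnus coefficients modulo $N_2$ of the $\iota_w(g)$ and the $\ell_w$ up to degree $n_0+1$, and the $\alpha_{w,u,u'}$. The number of $n$-types is bounded independently of $m$. The transversals of a given $(n-1)$-type form a set $Z$ as in Lemma 3.2.3.

Let $\by$ and $\by'$ have the same $(n-1)$-type, and write $\Delta$ for the value at $\by'$ minus the value at $\by$, modulo $N_1$. Counting supports, we see that $\Delta\ell_w$ vanishes below degree $n-1$. Its part of degree $n-1$ is a Lie element $\delta_w$ without base letters, and $X_w\delta_w$ is multilinear. Similarly, for $w\in\Sigma$, $\Delta\iota_w$ vanishes below degree $n$, and its part of degree $n$ is a homomorphism $\varepsilon_w:D_w\to\fL_n^{\rm ml}\otimes\Lambda$. The next lemma says that these differences can be prescribed.

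\hd{Lemma 3.4.3.}{\em Let $\by$ be a transversal and let $1\leq n\leq n_0$. Below, $I$ runs over the subsets of size $n$, and $\by'$ has the same $(n-1)$-type as $\by$.\\
{\rm (1)} Let $n\geq2$. The family $(\delta_w)$ is $\Phi$-invariant, satisfies $\sum_w[X_w,\delta_w]=0$, and is determined by the $\Delta\xi_I$. It is zero if they are zero. For a suitable choice of the $\Delta\xi_I$, it is the reduction of any given element of ${\cal D}_n^\Phi$.\\
{\rm (2)} For every $\theta\in(H\otimes\fL_n^{\rm ml})^\Phi$ there is a choice of the $\Delta\eta_I$ such that, whenever $\by'$ has these $\Delta\eta_I$ and all $\Delta\xi_I$ are zero,
$$\partial((\varepsilon_w))\equiv\theta\quad\mbox{modulo}\quad\sum_{w\in\tilde J}h_w\otimes[X_w,\fL_{n-1}].$$
Here $\fL_0=0$, and $\Delta\eta_I=0$ if $\theta$ has no term with set of indices $I$.}
\pf We compare the identities (3.3.2) for $\by$ and $\by'$ at monomials with no repeated letter. At such monomials the factor $x_w^{{\rm N}w-1}$ contributes nothing. We note two facts. For $w\in\tilde J$, every monomial of $\br_w-1$ contains $X_w$, so the support of its coefficient is the set of its indices. For $w\in\Sigma$, a coefficient of $\br_w$ depends only on coefficients of $\iota_w$ at proper submonomials, because $r_w$ has no linear term.

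(1) Take a multilinear monomial of degree $n$, without base letters. A term on the right of (3.3.2) corresponds to a factorization $uzu'$, where $z$ is a monomial of $\br_w$ of degree between $2$ and $n-1$. The coefficient of $z$ has support of size less than $n$. The support of $\alpha_{w,u,u'}$ has at most $(n-2)+1$ elements. So the right side is the same for $\by$ and $\by'$. The same holds for the terms with $w\in\Sigma$ on the left. The remaining terms give $\sum_w[X_w,\delta_w]=0$. The family is invariant because $\ell_{\phi w}=\phi\ell_w$.

Such a family is determined by the parts of the $\delta_w$ in which the index of $w$ is larger than all other indices. Indeed, suppose that these parts vanish. A monomial of $\sum_w[X_w,\delta_w]$ which begins with its letter of largest index then arises only from one term $-\delta_wX_w$, and (3.2.1) gives $\delta_w=0$. By invariance it suffices to know these parts for $w=(1,j)$, and by (3.4.1) they are the $\Delta\xi_I$. This proves (1).

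(2) Now $\Delta\ell_w$ vanishes below degree $n$. Let $\delta'_w$ be its part of degree $n$, so that $\delta'_{\phi w}=\phi\delta'_w$. Take a monomial $X_{w_1}\cdots X_{w_n}b$ in which the indices are distinct and $w_1$ has the largest one.

Consider a factorization $uzu'$ on the right of (3.3.2). The coefficient of $z$ in $\br_w$ is the same for $\by$ and $\by'$. This is clear unless $z=X_{w_1}\cdots X_{w_n}$, and in that case it follows from the proof of (1), since the $\delta_w$ vanish. When this coefficient is non-zero, the support of $\alpha_{w,u,u'}$ has fewer than $n$ elements, with one exception: $n\geq2$, $z=X_{w_n}b$ and $w=w_n$. In that case the coefficient of $z$ is the $b$-coordinate of $h_{w_n}$, and $\alpha_{w,u,u'}$ does not depend on $b$.

On the left, the terms with $w\in\tilde J$ change by $[X_w,\delta'_w]$. They contribute the coefficient of $X_{w_2}\cdots X_{w_n}b$ in $\delta'_{w_1}$. The terms with $w\in\Sigma$ contribute the coefficient of our monomial in $\sum_w(\varepsilon_w\otimes\pi_w)(\omega_w)$. Let $b$ vary, and recall that $\omega_w$ is alternating. We find that the coefficient in $H$ of $X_{w_1}\cdots X_{w_n}$ in $\partial((\varepsilon_w))$ is
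$$\sum_b\big(\mbox{coefficient of }X_{w_2}\cdots X_{w_n}b\mbox{ in }\delta'_{w_1}\big)\,b,$$
up to a multiple of $h_{w_n}$ if $n\geq2$. For $w_1=(1,j)$, (3.4.1) shows that these are the coefficients of $\Delta\eta_I$. We choose them to be those of $\theta$. By equivariance they then agree with those of $\theta$ for all $w_1$. By (3.2.1), the error is a sum of terms $h_{w_n}\otimes[v,X_{w_n}]$ with $v\in\fL_{n-1}$.\epf

\hd{3.5. Proof of Theorem 3.1.2.}
For $w=\phi w_i$ let $f_w:\fF_w\to\Pi$ send the standard pair to $(\phi\mu_i,\phi\lambda_i)$. For the other $w\in\Sigma$ let $f_w$ be trivial. In both cases $f_w(r_w)\in O_0$. A {\em specialization} is an equivariant homomorphism $s:\fF_J\to\Pi$ such that $s(x_w)$ is conjugate to $a_w$ for all $w\in\tilde J$. We say that $(\by,s)$ is {\em $n$-good} if
$$s\circ\iota_w\equiv f_w\ \bmod\gamma_{n+1}O_n\quad(w\in\Sigma),\qquad s(\ell_w)\in\gamma_nO_n\quad(w\in\tilde J),$$
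and the Frobenius elements of $\by$ satisfy (3). By (3.4.2), this depends only on $s$ and the $n$-type of $\by$. Every pair is $0$-good by convention.

We prove by induction on $n\leq n_0$ that there are an $n$-type and a specialization which are $n$-good, such that the transversals of this type have density at least $\epsilon_n$. The constants $\epsilon_n>0$ will not depend on $m$, and we take $\epsilon$ in 3.4 small in terms of them. Suppose that $s$ and a set $Z$ of transversals are given for $n-1$. By Lemma 3.2.3, every value of $(\xi_I,\eta_I)_{\#I=n}$ is taken on a subset of $Z$ of density at least $\epsilon_{n-1}/(2\#\Omega)$. Choose $\by\in Z$. If $n=1$, choose it with $\eta_{\{j\}}=h_j$ for $j\notin J_0$.

\smallskip
{\em Step 1: the longitudes.} This step is empty for $n=1$. Let $n\geq2$, and choose an equivariant family $\lambda_w\in\gr_{n-1}\Pi$ representing $s(\ell_w)$ modulo $\gamma_nO_{n-1}$. Put $\theta=\sum_wa_w\otimes\lambda_w$. We check the hypothesis of (3.3.1).

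For $n=2$, apply $s$ to the part of degree $2$ of (3.3.2), whose right side is zero. The terms with $w\in\Sigma$ cancel by (b), and the others give $b_2(\theta)$. For $n\geq3$, work modulo $\gamma_{n+1}O_{n-1}$. If $w\in\Sigma$, then $s\circ\iota_w$ and $f_w$ differ by a homomorphism to the center, so $s(\br_w)=1$. If $w\in\tilde J$, then $s(\br_w)=[a_w,\lambda_w]$ is central. So $s$ kills $R^{N_1}[R,\fF_J]$, and hence $b_n(\theta)=\prod_ws(\br_w)=1$.

By (3.3.1) and averaging, we may change the $\lambda_w$ equivariantly by multiples of $e_n$ so that $b_n(\theta)=0$. They still represent $s(\ell_w)$ modulo $\gamma_nO_n$. Lemma 3.2.2 and averaging give $(\delta_w)\in{\cal D}_n^\Phi$ with $\bar\delta_w=-\lambda_w$. By Lemma 3.4.3 (1) and (3.4.2), there are values of the $\xi_I$ such that $s(\ell_w)\in\gamma_nO_n$ for every transversal in $Z$ with these values. We replace $\by$ by one of them.

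\smallskip
{\em Step 2: the primes in $\Sigma$.} Put $A=\gamma_nO_n/\gamma_{n+1}O_n$. For $w\in\Sigma$, the maps $s\circ\iota_w$ and $f_w$ differ modulo $\gamma_{n+1}O_n$ by some $o_w\in\Hom(D_w,A)$. Now $s$ kills all $\br_w$ modulo $\gamma_{n+1}O_n$, so it defines an equivariant homomorphism on the Galois group. Hence $o=(o_w)$ is $\Phi$-invariant. Lift $-\partial(o)$ to $\theta\in(H\otimes\fL_n^{\rm ml})^\Phi$. If $n=1$, we can do so using only indices in $J_0$, which preserves (3).

Choose the $\eta_I$ by Lemma 3.4.3 (2). The transversals in $Z$ with the chosen values of the $\xi_I$ and $\eta_I$ have density bounded below. So one $n$-type occurs among them with density at least some $\epsilon_n>0$. Let $\by'$ be of this type, and let $o'$ be its family of differences. By the lemma, (3.4.2) and averaging,
$$\partial(o')=\sum_{w\in\tilde J}h_w\otimes[a_w,g_w]$$
for an equivariant family $g_w\in\gr_{n-1}\Pi$. For $n=1$ the right side is zero.

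We now multiply $s$, modulo $\gamma_{n+1}O_n$, by an equivariant homomorphism $\psi:\fF_J\to A$. This adds $(\psi\circ\iota_w)$ to $o'$. The part of degree $2$ of (3.3.2) gives
$$\partial((\psi\circ\iota_w))=\sum_{w\in\tilde J}h_w\otimes\psi(x_w).$$
We take $\psi(x_w)=-[a_w,g_w]$, which makes $\partial$ of the new family zero. By (3.3.3) and averaging, we can then choose $\psi$ on $\fF_\emptyset$ so that the new family is zero. The product lifts to a specialization: we conjugate $s(x_w)$ by a lift of $g_w$, and on $\fF_\emptyset$ we use the lifting property. The $s(\ell_w)$ do not change modulo $\gamma_nO_n$. This completes the induction.

\smallskip
Finally, let $(\by,s)$ be $n_0$-good. Modulo $O$, the map $s$ kills all relators and all longitudes, and it equals $f_w$ at $w\in\Sigma$. So it defines an equivariant homomorphism from $G_{\Sigma\cup\Phi\by}(E)$ to $\Pi/O$. It is surjective by the Frattini argument. Hence we can change the prolongation of $y_j$ so that its inertia generator is sent to $a_j$ itself. Extending by the identity of $\Phi$, we obtain $\rho$.\epf

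\sect{4. Arithmetic realization}

In this section, we choose the base field, apply Theorem 3.1.2 to the model of Section 2, and prove the Main Theorem.

\hd{4.1. Base fields with many units.}
Let $E/F$ be a Galois extension with group $\Phi$, where $p\nmid\#\Phi$ and $\zeta_p\in F$. We write $\rk(E)$ for the dimension of ${\rm Cl}(E)/p$, and we put
$$U=\Gal\big(E(\sqrt[p]{{\cal O}_E^\times})/E\big).$$
By the unit theorem, $U$ contains a free $\Fp[\Phi]$-module of rank $r_2(F)-1$. We call split primes {\em independent} if their Frobenius elements in $U$ are linearly independent over $\Fp[\Phi]$. Let $\chi$ be a character of $G_E$ ramified only at split primes. The reciprocity law, applied to $\chi$ and the Kummer characters of units, gives by (1.1.1)
$$\sum_w\chi(\tau_w)\,{\rm Frob}_w=0\quad\mbox{in }U. \leqno{(4.1.1)}$$
In particular, a character which is unramified outside the conjugates of a set of independent primes is unramified everywhere.

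\hd{Lemma 4.1.2.}{\em Let ${\cal C}$ be a quotient of the $\Phi$-module ${\rm Cl}(E)/p$, and let $n\leq r_2(F)-1-\dim{\cal C}$. Then there are $n$ independent primes with any prescribed classes in ${\cal C}$.}
\pf The elements of $G_E$ which are trivial in ${\cal C}$ map onto a submodule of $U$ of codimension at most $\dim{\cal C}$. It contains a free module $U'$ of rank $n$. Choose an equivariant projection $U\to U'$. By Chebotarev's theorem, there are split primes with the prescribed classes whose Frobenius elements project to a basis of $U'$.\epf

The next proposition is a variant of the base change arguments of [O].

\hd{Proposition 4.1.3.}{\em Suppose that $r_2(F)\geq2$ and that the class number of $F$ is prime to $p$. Then there is a tower $F=F_0\subset F_1\subset\cdots$ of cyclic extensions of degree $p$, all with class number prime to $p$, such that $\rk(EF_i)$ is bounded.}
\pf Put $r_2=r_2(F)$ and $\kappa=\rk(E)$. Let ${\cal C}$ be a quotient module of ${\rm Cl}(E)/p$ whose dimension $s$ is as large as possible subject to $s\leq(r_2-2)/2$. Then $s=\kappa$ or $s>(r_2-2)/2-\#\Phi$. Choose independent primes $w_1,\dots,w_s$ whose classes form a basis of ${\cal C}$, and let $u_i\in U$ be their Frobenius elements. Choose one more element $u$ independent of them. Let ${\bf e}$ be the idempotent of the trivial character of $\Phi$, and choose a further split prime $w_0$ with Frobenius $u_0=(1-{\bf e})u-\sum_{i\geq 1}u_i$.

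The element $u_0+\dots+u_s$ fixes the $p$-th roots of the units of $F$. By class field theory, $G_F$ has a character $\chi$ which is ramified exactly at the primes below $w_0,\dots,w_s$. The only linear relations among the conjugates of $u_0,\dots,u_s$ are the multiples of their total sum. By (4.1.1), every character of $G_E$ unramified outside these primes is a multiple of $\chi$ plus an unramified character.

Let $F_1$ be the field of $\chi$ and let $\tau$ generate $\Gal(EF_1/E)$. Let ${\cal X}$ be the group of unramified characters of $EF_1$. A $\tau$-invariant element of ${\cal X}$ extends to $G_E$, because an inertia group splits the corresponding central extension. So ${\cal X}^\tau$ is the group of unramified characters of $E$. It has no non-zero $\Phi$-invariants. Hence ${\cal X}^\Phi=0$, and the class number of $F_1$ is prime to $p$.

The elements of $(\tau-1){\cal X}$ vanish on the primes over $w_1,\dots,w_s$, as these are fixed by $\tau$. So ${\cal X}^\tau\cap(\tau-1){\cal X}$ has dimension at most $\kappa-s$. Thus $\tau$ has $\kappa$ Jordan blocks on ${\cal X}$, of which at most $\kappa-s$ are non-trivial, and
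$$\rk(EF_1)\leq\kappa+(p-1)(\kappa-s).$$
We repeat this construction. The ratio $\kappa/r_2$ drops at each step by at least $(1-1/p)s/r_2$. If $s\neq\kappa$ and $r_2$ is large, this is at least $1/4$. So eventually $s=\kappa$ at every step, and then $\kappa$ no longer grows.\epf

\hd{4.2. Construction of the field.}
Let $X,f,\Gamma,N$ be as in the Main Theorem, and let $P,P_1,\Phi,B,\Pi,\varphi$ and $a_0,\dots,a_d$ be as in Section 2. Put $K={\rm Ker}(\varphi)$ and $\Pi_1=\varphi^{-1}(P_1)$ in $\Pi$. We use three kinds of commuting pairs in $\Pi$:
\smallskip

\noindent(A) the meridian and the longitude of each boundary torus of $B$;\\
(B) the pairs $(g,1)$, where $g$ runs over a finite set of generators of $K$;\\
(C) the pairs $(a_i,1)$ for $1\leq i\leq d$, which will be repeated.
\smallskip

\noindent Their classes in $\bigwedge^2\Pi^{\rm ab}$ add up to zero, because $\partial B$ bounds.

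By Lemma 2.3.1 (1), for each of the finitely many $c\in Z^3(\Gamma,\Z/N)$ there is a continuous cochain $\beta$ on $\Pi_1\rtimes\Phi$ with $d\beta=c\circ\pr\circ\varphi$. Choose a $\Phi$-stable open normal subgroup $O\subset K^p[K,\Pi]$ of $\Pi$ such that all these $\beta$ are defined modulo $O$.

A pair of type (A), (B), (C), or the pair $(a_0,1)$, defines an action of $\Z^2$ on $P/P_1$. For each orbit we get a subgroup $Q\subset\Z^2$ of finite index and, after a conjugation, a homomorphism $Q\to\Pi_1$. For type (A), these are the groups of the boundary tori of $\tilde B$, and we use the conjugations given by their base paths. Define a $2$-cocycle on $Q$ by
$$\xi=\beta|_Q-x_Q. \leqno{(4.2.1)}$$
On a distinguished torus, $x_Q$ is a trivialization of its boundary value. In all other cases $Q\to\Gamma$ kills the meridian. There we take for $x_Q$ a cochain with coboundary the pull-back of $c$, defined on a finite $p$-quotient of the cyclic group $Q/\langle\mbox{meridian}\rangle$. For the pairs $(g,1)$ the map $Q\to\Gamma$ is trivial, since $\varphi(g)$ is admissible, and we take $x_Q=0$.

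There are finitely many such data. Choose a $p$-power $N_0$, divisible by $N^2$ and by the exponent of $\Pi/O$, such that all $x_Q$ are defined on $Q/N_0\Z^2$. Let $N_1$ be a power of $p$ which is divisible by $NN_0$ and large enough for Theorem 3.1.2. This is the number $N_1$ of the Main Theorem.

Let $k_0$ be as in the Main Theorem. The top $F_0$ of its $p$-class field tower has class number prime to $p$. Choose a cyclic extension $E_0/F_0$ with group $\Phi$. Let $F$ be a high layer of the tower in Proposition 4.1.3 and put $E=E_0F$. We repeat each pair of type (C) $\rk(E)$ times. The number of pairs and the set $J$ stay bounded as $F$ goes up the tower, while $r_2(F)$ tends to infinity. So Lemma 4.1.2 allows us to attach a prime $w$ to each pair, then to choose $\Sigma$, and then to choose elements $h_j\in H$ for $j\notin J_0$, in such a way that:
\smallskip

\noindent(4.2.2) the Frobenius elements of the primes $w$ and the images of the $h_j$ in $U$ are linearly independent over $\Fp[\Phi]$;\\
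(4.2.3) for each $i\geq1$, the primes attached to the copies of $(a_i,1)$ generate ${\rm Cl}(E)/p$.
\smallskip

Theorem 3.1.2 now gives primes $y_j$ and a surjection $\rho:G_F\to(\Pi/O)\rtimes\Phi$. Let $\tilde L/F$ be the extension with group $P\rtimes\Phi$ cut out by $\varphi\circ\rho$. Let $k$ and $L$ be the fixed fields of $P_1\rtimes\Phi$ and of ${\rm Ker}(\pr)$. Then $\Gal(L/k)=\Gamma$.

Let $v$ be the prime of $F$ below one of the primes $w$ or $y_j$. The primes of $k$ over $v$ correspond to the orbits of its pair on $P/P_1$. Their completions are the extensions of $F_v$ belonging to the groups $Q$, and their inertia groups correspond to the meridians. We let $S=\{\fp_1,\dots,\fp_r\}$ consist of the primes which correspond to the distinguished tori. These are unramified over $F$. So by 1.1 and Proposition 2.2.2 (2) they have standard pairs whose images in $\Gamma$ are $(f(m_i),f(l_i))$. Here the conjugations given by the base paths are realized by prolongations, since $\rho$ is surjective.

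At the other primes of $k$ over such a $v$, the meridian is killed in $\Gamma$. At all remaining primes, the inertia group has image of order prime to $p$ under $\rho$. Hence $L/k$ is unramified outside $S$. We obtain a surjection
$$\theta:G_S(k)\longrightarrow\Gamma$$
which satisfies (0.2). As $F$ goes up the tower, we get infinitely many fields $k$.

\hd{4.3. The Galois group.}
Let ${\cal X}$ be the finite group of characters of $G_{\tilde L}$ which are unramified outside the primes over the conjugates of the primes of type (A). Let ${\cal X}_0\subset{\cal X}$ consist of the restrictions of the unramified characters of $G_E$. Since $P$ is generated by inertia groups, ${\cal X}_0\simeq\Hom({\rm Cl}(E),\Fp)$.

\hd{Proposition 4.3.1.}{\em We have ${\cal X}={\cal X}_0$.}
\pf The field cut out by ${\cal X}$ is Galois over $E$, and its group is a $p$-group of exponent dividing $N_1$. So the two elements of any standard pair commute in this group.

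Suppose that ${\cal X}\neq{\cal X}_0$. Since $P$ is a $p$-group, there is $\chi\in{\cal X}\setminus{\cal X}_0$ which is $P$-invariant modulo ${\cal X}_0$. At a prime of type (C) attached to $(a_i,1)$, the element $\sigma$ fixes $\tilde L$ and commutes with $\tau$, which acts on $\tilde L$ as $\varphi(a_i)$. So $\varphi(a_i)\chi-\chi\in{\cal X}_0$ vanishes on $\sigma$. By (4.2.3) it is zero. The $\varphi(a_i)$ generate $P$, so $\chi$ is $P$-invariant.

Hence $\chi$ defines a central extension $P'$ of $P$ by $\Fp$ and a surjection $\rho':G_E\to P'$. The images in $P$ of the pairs of type (A), and of their $\Phi$-conjugates, have commuting lifts in $P'$, namely the images of standard pairs. By Lemma 2.3.1 (3), $\varphi$ lifts to a homomorphism $\psi:\Pi\to P'$. Every such lift kills $K^p[K,\Pi]$, hence $O$. So $\rho'$ and $\psi\circ\rho$ differ by a character $\vartheta$ of $G_E$, which is unramified outside the conjugates of the primes $w$ and $y_j$.

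The extension $\rho'$ is unramified at the conjugates of $y_{(0,0)}$, because $\varphi(t)=1$. By Lemma 2.3.1 (2), we may multiply $\psi$ by a character of $\Pi$ so that $\psi(t)=1$, and so that $\psi(\phi a_i)$ is the image under $\rho'$ of the inertia generator at $\phi y_{(i,0)}$, for all $\phi$ and all $i\geq1$. Then $\vartheta$ is unramified at the conjugates of the $y_j$ with $j\in J_0$. By (4.2.2) and (4.1.1), it is unramified everywhere.

At the primes of type (B), $\rho'$ is unramified. Therefore $\psi$ kills the generators of $K$. So $\psi\circ\rho$ is trivial on $G_{\tilde L}$, and $\chi$ is the restriction of $\vartheta$. This contradicts $\chi\notin{\cal X}_0$.\epf

\hd{Corollary 4.3.2.}{\em The map $\theta$ is an isomorphism.}
\pf Let $\chi$ be a character of $G_L$ unramified outside the primes over $S$. We must show that $\chi=0$. Its restriction to $G_{\tilde L}$ lies in ${\cal X}={\cal X}_0$, and it is invariant under $\Phi\subset\Gal(\tilde L/L)$. Since the class number of $F$ is prime to $p$, this restriction is zero. So $\chi$ is a character of $\Gal(\tilde L/L)={\rm Ker}(\pr)$. It kills the conjugates of $\Phi$, whose order is prime to $p$. It also kills the conjugates of the non-distinguished meridians, which lie in inertia groups outside $S$. By Proposition 2.2.2 (3), $\chi=0$.\epf

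\hd{4.4. The Chern-Simons invariants.}

\hd{Proposition 4.4.1.}{\em The equality {\rm (0.3)} holds.}
\pf Fix $c$ and $x$, and use the $x_i$ on the distinguished tori in (4.2.1). We compute (1.2.3) with the cochain $\beta\circ\rho$ on $G_k$.

Consider first a prime of $k$ whose prime in $F$ is not below any $w$ or $y_j$. The local cocycle is inflated from an extension of $\widehat{\Z}$ by a finite group of order prime to $p$. Such a group has trivial $H^2(-,\Z/N)$, so this prime contributes zero.

At any other prime the local cocycle is the pull-back of a cocycle $\xi$ of (4.2.1). By Lemma 1.1.2 it contributes $\langle\xi,[T_Q]\rangle$. For a pair $(g,1)$, the cocycle $\xi$ is inflated from the projection of $Q$ to an infinite cyclic group, so the contribution is zero. Only the pairs of type (A) remain, and hence
$$CS^x_{k,S}(\theta)=\sum_{T\subset\partial\tilde B}\langle\beta|_T-x_T,[T]\rangle.$$
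As in (1.2.1), the right side is the value of the relative cocycle $(c\circ\pr\circ\varphi,(x_T))$ on the fundamental class of $\tilde B$. For a non-distinguished torus $T$, the cochain $x_T$ extends over the solid torus which fills in $T$, and it trivializes the cocycle there. So this value is $CS^x_{\tilde X}(\pr\circ\varphi)$. By Proposition 2.2.2 (2), it equals $CS^x_X(f)$.\epf

Subsection 4.2, Corollary 4.3.2 and Proposition 4.4.1 together prove the Main Theorem.

\sect{5. Partition functions, class field towers and Milnor invariants}

In this section, we assume that $p$ is an odd regular prime. It would suffice to assume that every field $\Q(\zeta_{p^a})$ has a finite $p$-class field tower.

\hd{5.1. Dijkgraaf-Witten partition functions.}

\hd{Theorem 5.1.1.}{\em Let $X$ be the exterior of an $r$-component link in a closed, connected, oriented $3$-manifold, and let $N>1$ be a power of $p$. There are infinitely many number fields $k$ with a set $S$ of $r$ primes and standard pairs such that
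$$Z_{k,S}=Z_X$$
for every $p$-group $G$ of order at most $N$ and every $c\in Z^3(G,\Z/N)$.}
\pf Let $\Gamma$ be the quotient of $\pi_1(X)$ by the intersection of the kernels of all homomorphisms to $p$-groups of order at most $N$. It is a finite $p$-group of exponent dividing $N$. Apply the Main Theorem to the projection $f$. Then $\theta$ and $f$ give bijections
$$\Hom(G_S(k),G)\simeq\Hom(\Gamma,G)\simeq\Hom(\pi_1(X),G).$$
They preserve boundary values by (0.2). They preserve Chern-Simons invariants by (0.3), applied to the pull-backs of $c$ to $\Gamma$. So the sums (1.2.4) agree term by term.\epf

Every class in $H^3(G,\mathbb{R}/\Z)$ is killed by $\#G$, so it comes from $H^3(G,\Z/N)$. Thus all Dijkgraaf-Witten theories of $p$-groups are covered. In particular, any relation among finitely many of their partition functions which holds for all pairs $(k,S)$ holds for all links.

\hd{5.2. Class field towers with prescribed fundamental class.}
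Let $k$ contain $\zeta_N$ and have a finite $p$-class tower group $\Gamma$. Kim's invariant of the tower is a linear form on $H^3(\Gamma,\Z/N)$. The corresponding element of $H_3(\Gamma,\Z/N)$ is the Artin-Verdier fundamental class (cf. [SW]).

\hd{Theorem 5.2.1.}{\em Let $\Gamma$ be a finite $p$-group, let $\delta\in H_3(\Gamma,\Z)$ and let $N>1$ be a power of $p$. There are infinitely many number fields containing $\zeta_N$ whose $p$-class tower group is isomorphic to $\Gamma$ by an isomorphism which sends the Artin-Verdier fundamental class to $\delta$ modulo $N$.}
\pf We may enlarge $N$. Represent $\delta$ by a closed, connected, oriented $3$-manifold with a homomorphism to $\Gamma$, and apply the Main Theorem with $r=0$.\epf

For example, we get the arithmetic counterpart of Sullivan's theorem on cup products in $3$-manifolds ([Su]). We write $b$ for the mod $p$ Bockstein.

\hd{Corollary 5.2.2.}{\em Let $W$ be a finite dimensional $\Fp$-vector space with an alternating trilinear form and a symmetric bilinear form. There is a number field $k$ containing $\zeta_p$, with an isomorphism $H^1_{\mbox{\scriptsize\rm\'et}}({\rm Spec}\,{\cal O}_k,\Fp)\simeq W$, under which these forms are $\chi\cup\chi'\cup\chi''$ and $\chi\cup b\chi'$.}
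\pf Let $\Gamma$ be the dual of $W$. A $3$-torus mapping to $B\Gamma$ gives any decomposable alternating form and the zero bilinear form. A lens space $L(p,1)$ gives the zero trilinear form and, up to sign, the square of any linear form. Sums of these give any pair of forms. Now apply Theorem 5.2.1.\epf

\hd{5.3. Milnor invariants.}
The Milnor invariants of a link in $S^3$ are the Magnus coefficients of the words which express its longitudes in terms of its meridians in the nilpotent quotients of the link group. For primes one expresses Frobenius elements in terms of inertia generators in the same way ([Mo1], [Mo2]).

\hd{Theorem 5.3.1.}{\em Let $\pi$ be the group of an $r$-component link in $S^3$, let $n\geq2$, and let $N>1$ be a power of $p$. There are a number field $k$ of class number prime to $p$, a set $S$ of $r$ primes with standard pairs $(\tau_i,\sigma_i)$, and an isomorphism
$$G_S(k)\stackrel{\sim}{\longrightarrow}\pi/\pi^N\gamma_n\pi;\qquad\tau_i\mapsto m_i,\quad\sigma_i\mapsto l_i.$$
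In particular, the $\sigma_i$ are given by the same words in $\tau_1,\dots,\tau_r$ as the longitudes are in the meridians.}
\pf Apply the Main Theorem to the projection onto the finite $p$-group on the right. This group is generated by the meridians. So $G_S(k)$ is generated by inertia groups, and $k$ has no non-trivial unramified $p$-extension.\epf

For instance, there are pairs of primes which form a Whitehead link, and sets of $r$ primes which form a trivial link, to any prescribed depth.

\bigskip\noindent{\bf References}
\begin{flushleft}\small
{[BCGKPT]} F. M. Bleher, T. Chinburg, R. Greenberg, M. Kakde, G. Pappas, M. Taylor, Cup products in the \'etale cohomology of number fields. New York J. Math. {\bf 24} (2018), 514--542.\\
{[CKKPY]} H.-J. Chung, D. Kim, M. Kim, J. Park, H. Yoo, Arithmetic Chern-Simons theory II. arXiv:1609.03012.\\
{[DW]} R. Dijkgraaf, E. Witten, Topological gauge theories and group cohomology. Commun. Math. Phys. {\bf 129} (1990), 393--429.\\
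{[Fe]} J. Feuerpfeil, Bockstein spectral sequences and applications to the tame Fontaine Mazur conjecture. arXiv:2608.10811.\\
{[HL]} N. Habegger, X.-S. Lin, The classification of links up to link-homotopy. J. Amer. Math. Soc. {\bf 3} (1990), 389--419.\\
{[HMR]} F. Hajir, C. Maire, R. Ramakrishna, On Ozaki's theorem realizing prescribed $p$-groups as $p$-class tower groups. arXiv:2204.08408.\\
{[HKM]} H. Hirano, J. Kim, M. Morishita, On arithmetic Dijkgraaf-Witten theory. arXiv preprint, June 2021.\\
{[KiK]} K.-S. Kim, Maximal unramified $p$-extensions with prescribed Galois groups: a quantitative refinement of Ozaki's theorem. arXiv:2609.22766.\\
{[Ki]} M. Kim, Arithmetic Chern-Simons theory I. arXiv:1510.05818.\\
{[Ko]} H. Koch, Galois Theory of $p$-Extensions. Springer, 2002.\\
{[KP]} P. Koymans, C. Pagano, Higher R\'edei reciprocity and integral points on conics. arXiv:2005.14157.\\
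{[La]} J. Labute, Mild pro-$p$-groups and Galois groups of $p$-extensions of $\Q$. J. Reine Angew. Math. {\bf 596} (2006), 155--182.\\
{[LP]} J. Lee, J. Park, Arithmetic Chern-Simons theory with real places. arXiv:1905.13610.\\
{[Le]} J. Levine, Addendum and correction to: Homology cylinders: an enlargement of the mapping class group. Algebr. Geom. Topol. {\bf 2} (2002), 1197--1204.\\
{[Li]} W. B. R. Lickorish, A representation of orientable combinatorial $3$-manifolds. Ann. of Math. {\bf 76} (1962), 531--540.\\
{[MS]} C. Maire, K. Sankara, On $S$-split $p$-Hilbert class field towers with prescribed Galois groups. arXiv:2508.07946.\\
{[Mc]} C. McDiarmid, On the method of bounded differences. In: Surveys in Combinatorics 1989, London Math. Soc. Lecture Note Ser. {\bf 141}, 148--188.\\
{[Mo1]} M. Morishita, On certain analogies between knots and primes. J. Reine Angew. Math. {\bf 550} (2002), 141--167.\\
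{[Mo2]} M. Morishita, Knots and Primes. Universitext, Springer, 2012.\\
{[NSW]} J. Neukirch, A. Schmidt, K. Wingberg, Cohomology of Number Fields. Second edition, Springer, 2008.\\
{[O]} M. Ozaki, Construction of maximal unramified $p$-extensions with prescribed Galois groups. Invent. Math. {\bf 183} (2011), 649--680.\\
{[SW]} W. Sawin, M. M. Wood, Distributions of unramified extensions of global fields. arXiv:2602.21032.\\
{[Sm]} A. Smith, $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture. arXiv:1702.02325.\\
{[St]} J. Stallings, Homology and central series of groups. J. Algebra {\bf 2} (1965), 170--181.\\
{[Su]} D. Sullivan, On the intersection ring of compact three manifolds. Topology {\bf 14} (1975), 275--277.\\
{[V]} D. Vogel, On the Galois group of $2$-extensions with restricted ramification. J. Reine Angew. Math. {\bf 581} (2005), 117--150.\\
{[Wa]} L. C. Washington, Introduction to Cyclotomic Fields. Second edition, Springer, 1997.
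\end{flushleft}

\end{document}
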